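\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\Res}{Res}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\Ca}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\Sch}{\mathscr S}
\newcommand{\HH}{\mathbb H}
\newcommand{\bR}{\mathbf R}
\newcommand{\bC}{\mathbf C}
\newcommand{\bT}{\mathbf T}
\newcommand{\bv}{\mathbf v}
\newcommand{\be}{\mathbf e}
\newcommand{\RH}{\mathrm{RH}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Inverse scattering for ILW]{The Inverse Scattering Transform and Soliton Resolution for the Intermediate Long Wave Equation}
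\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we solve the inverse scattering problem for the Intermediate Long Wave (ILW) equation on the line, for potentials of arbitrary size. Perry and Wu constructed the direct transform for small potentials and left open whether their nonlocal Riemann-Hilbert problem can be solved. We construct the transform for every real potential in $L^1_1\cap L^2$ and show that the Riemann-Hilbert problem has exactly one solution, so that the scattering data determine the potential. On the Schwartz class, we show that the transform is a bijection onto an explicit set of data and that it solves the Cauchy problem. As an application, every Schwartz solution converges uniformly in space to a finite sum of solitons.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main results}
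With the depth normalized to $1$, the Intermediate Long Wave equation for a real function $u(x,t)$ reads
\begin{equation}\label{ILW}
u_t+u_x+2uu_x+Tu_{xx}=0,\qquad T=i\coth D,\quad D=\tfrac1i\partial_x .
\end{equation}
It models internal waves \cite{KKD}, and has the Korteweg-de Vries (KdV) and Benjamin-Ono (BO) equations as limiting cases. It is globally well-posed for smooth data \cite{ABFS} and in $L^2$ \cite{IS}. Its solitons \cite{Jo} are the waves $Q_\kappa(x-c_\kappa t)$, where
\[
Q_\kappa(x)=\frac{2\kappa\sin2\kappa}{\cosh2\kappa x+\cos2\kappa},\qquad c_\kappa=1-2\kappa\cot2\kappa,\qquad 0<\kappa<\tfrac\pi2 .
\]

A formal inverse scattering theory for \eqref{ILW} goes back to \cite{SAK,KAS}. After early work of Klipfel \cite{Kl}, Perry and Wu \cite{PW} made the direct half of this theory rigorous for $u$ small in $L^1_1\cap L^2_1$. They showed that a Jost solution satisfies a nonlocal Riemann-Hilbert (RH) problem, and recovered $u$ from that Jost solution when $u$ is small in a weighted $H^2$ space. For large $u\in L^1_2\cap L^\infty$ they proved that there are finitely many bound states. They did not solve the RH problem or show that its solution is unique. Since then, Killip, Vi\c san and Wu \cite{KVW} have constructed the transmission coefficient off the spectrum for all $u\in C_0^\infty$, and expressed it through the perturbation determinant of \cite{HKV}. Mitchell \cite{Mi} has analyzed the inverse problem for certain soliton ensembles. We know of no earlier rigorous treatment of the inverse problem in the presence of reflection, even for small data.

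To state our results we recall the setting of \cite{PW}. Let
\[
p(\xi,\zeta)=\xi-\zeta(1-e^{-2\xi}),\qquad Z(\xi)=\frac{\xi}{1-e^{-2\xi}} .
\]
The spectral problem is $p(D,\zeta)N=uN$. For $\imag\zeta\le0$, the Jost solution normalized at $+\infty$ (called $N_1$ in \cite{PW}) is defined by
\begin{equation}\label{eq:N}
N(\cdot,\zeta)=1+G(\cdot,\zeta)*(uN(\cdot,\zeta)),\qquad
G(x,\zeta)=\frac1{2\pi}\int_{\R+i\beta}\frac{e^{ix\xi}}{p(\xi,\zeta)}\,d\xi ,
\end{equation}
with any $\beta\in(0,\frac\pi2]$. The continuous spectral parameter is $k=Z(\lambda)\in(0,\infty)$, $\lambda\in\R$, and it carries the involution $k^*=Z(-\lambda)$. The bound states will lie on the curve
\[
\Gamma=\{\zeta\in\C_+ \mid \arg\zeta=2\imag\zeta\}=\{\kappa\cot2\kappa+i\kappa \mid 0<\kappa<\tfrac\pi2\}.
\]

\begin{definition}
A set of data $\Sigma=\{\rho,(\zeta_j,C_j)_{j=1}^J\}$, $0\le J<\infty$, is \emph{admissible} if the $\zeta_j$ are distinct points of $\Gamma$, $C_j>0$, $\rho\in L^2(0,\infty)$, and the function
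\[
r(\lambda)=\Big|\frac{1-2k^*}{1-2k}\Big|^{1/2}\rho(k)
\]
satisfies $|r|\le1$ and $r(-\lambda)=\overline{r(\lambda)}$. We write $\kappa_j=\imag\zeta_j$, $\lambda_j=2i\kappa_j$, $c_j=c_{\kappa_j}$, and list the $\kappa_j$ in increasing order.
\end{definition}

Given such data and $x\in\R$, the RH problem asks for a function $W(\zeta)$ with the following properties.
\begin{enumerate}[(i)]
\item $W$ is holomorphic on $\C\setminus[0,\infty)$ apart from at most simple poles at the $\zeta_j$, and is bounded outside every neighborhood of these points.
\item $W(k+i0)-W(k-i0)=\rho(k)e^{i\lambda x}W(k^*-i0)$ for almost every $k>0$.
\item $\Res_{\zeta_j}W=iC_je^{\lambda_j(1+ix)}W(\overline{\zeta_j})$ for each $j$.
\item $W(\zeta)\to1$ as $\zeta\to-\infty$ along the real axis.
\end{enumerate}
Let $\X$ be the space of real functions in $L^1_1\cap L^2$. Our first theorem removes the smallness assumption from the main result of \cite{PW}, weakens its decay and regularity assumptions, and adds uniqueness.

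\begin{theorem}\label{thm:A}
Let $u\in\X$.
\begin{enumerate}[(a)]
\item For $\imag\zeta\le0$, \eqref{eq:N} has exactly one solution that is $O(1+x_-)$.
\item The scattering data $\Sigma(u)$ of Definition \ref{def:data} are admissible, and for an absolute constant $C$,
\begin{equation}\label{eq:Barg}
J\le1+C(1+\|u\|_{L^2}^2)\|xu\|_{L^1}.
\end{equation}
\item For each $x$, $N(x,\cdot)$ extends meromorphically to $\C\setminus[0,\infty)$ and tends to $1$ as $|\zeta|\to\infty$. It is the only solution of (i)--(iv) with data $\Sigma(u)$.
\item $N(x,0)=\exp(-i\int_x^\infty u)$, and $u=-2\real\lim_{\zeta\to-\infty}\zeta(N(\cdot,\zeta)-1)$ with convergence in $L^2+L^\infty$.
\end{enumerate}
In particular, $u\mapsto\Sigma(u)$ is injective on $\X$.
\end{theorem}

On the Schwartz class we can also describe the range. Let $\mathfrak D$ be the set of admissible data for which $r\in\Sch(\R)$, $|r(\lambda)|<1$ for $\lambda\ne0$, and
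\begin{equation}\label{eq:thr}
\text{either}\quad |r(0)|<1,\qquad\text{or}\quad r(0)=-1\ \text{ and }\ \lim_{\lambda\to0}\frac{1-|r(\lambda)|^2}{\lambda^2}>0 .
\end{equation}
We call the second alternative the generic case.

\begin{theorem}\label{thm:B}
The map $u\mapsto\Sigma(u)$ is a bijection from the real Schwartz functions onto $\mathfrak D$. For every $\Sigma\in\mathfrak D$ and $x\in\R$, problem (i)--(iv) has a unique solution $W(x,\zeta)$, and the inverse map is given by $u=DW(\cdot,0)/W(\cdot,0)$.
\end{theorem}

\begin{theorem}\label{thm:C}
Let $u_0\in\Sch(\R)$ be real with data $\{\rho,(\zeta_j,C_j)\}$, and let $\omega(\lambda)=\lambda(\lambda\coth\lambda-1)$. The potential $u(\cdot,t)$ with data
\begin{equation}\label{eq:flow}
\Sigma(t)=\{\rho e^{it\omega(\lambda)},\ (\zeta_j,\,C_je^{2\kappa_jc_jt})\}
\end{equation}
is the unique solution of \eqref{ILW} in $C^1(\R;\Sch)$ with initial value $u_0$.
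\end{theorem}

The law \eqref{eq:flow} is the one derived formally in \cite[Appendix A]{PW}. It leads to soliton resolution, with no smallness or genericity assumption.

\begin{theorem}\label{thm:D}
In the setting of Theorem \ref{thm:C},
\[
\lim_{t\to+\infty}\ \sup_{x\in\R}\Big|u(x,t)-\sum_{j=1}^JQ_{\kappa_j}(x-c_jt-\delta_j)\Big|=0,
\qquad
e^{2\kappa_j\delta_j}=\frac{C_j}{2\kappa_j}\prod_{l>j}\Big|\frac{\zeta_j-\zeta_l}{\zeta_j-\overline{\zeta_l}}\Big|^2 .
\]
\end{theorem}

Negative times are covered by the symmetry $(x,t)\mapsto(-x,-t)$. We do not obtain a rate of decay or an asymptotic profile for the remainder. For KdV, the emergence of solitons is classical \cite{ES}. For BO, soliton resolution was recently proved by Gassot, G\'erard and Miller \cite{GGM} from an explicit formula. For ILW, decay in certain regions was proved in \cite{MPS}, and numerical evidence for resolution is given in \cite{ACM}.

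Three observations drive the proofs. First, $p(D+\frac{i\pi}2,\zeta)-u$ has imaginary part at least $\frac\pi2$ for every real $u$. This replaces smallness (Sections \ref{sec:green}--\ref{sec:bound}). Second, the jump (ii) is given by a self-adjoint operator that commutes with multiplication by $\log k-2k$. This yields a vanishing lemma for real $x$, where the usual positivity argument gives terms of opposite signs (Section \ref{sec:RH}). Third, positivity does hold when $x$ is replaced by $x+i$, and it gives a stability estimate that is uniform in time (Section \ref{sec:res}).

The framework around these observations is borrowed. The Green's functions, the coefficients $a,b$ and the form of the RH problem come from \cite{KAS,PW}. Theorem \ref{thm:B} and the use of left and right data are modeled on the Schr\"odinger theory \cite{Fa,DT}. Existence from a vanishing lemma follows \cite{Zh}, and the differential equations are derived by the dressing method \cite{ZS}. The scalar model solution in Section \ref{sec:res} is the analogue of the one in \cite{DZ}, and passing to weak limits in moving frames is in the spirit of \cite{GGM,BKV}. Apart from textbook facts, everything we use is proved below.

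\subsection{Notations and conventions}
The following symbols are used throughout.

\medskip
\begin{tabular}{@{}l@{\qquad}l@{}}
$\C_\pm$, $S$ & the open half planes, and the strip $\{0<\imag z<2\}$\\
$x_\pm$, $L^p_\mu$ & $\max(0,\pm x)$, and the space of $f$ with $\langle x\rangle^\mu f\in L^p$\\
$\hat f$, $\langle f,g\rangle$ & $\int fe^{-ix\xi}\,dx$ and $\int f\bar g$\\
$\HH^2_\pm$, $P_\pm$ & the Hardy spaces of $\C_\pm$, and the projections onto them\\
$W_\pm(k)$ & the boundary values $W(k\pm i0)$\\
$\Ca f(\zeta)$ & $\frac1{2\pi i}\int_0^\infty\frac{f(k)}{k-\zeta}\,dk$\\
$f^*$ & the function $k\mapsto f(k^*)$, equivalently $\lambda\mapsto f(-\lambda)$\\
$\nu$, $\ell$ & $1-2k$ and $\log k$\\
$B(\zeta)$ & $\prod_j(\zeta-\zeta_j)/(\zeta-\overline{\zeta_j})$\\
$E(\zeta)$ & $\frac12\log(2\zeta)-\zeta+\frac12$, with $0\le\arg\zeta\le\pi$
\end{tabular}
\medskip

Functions of $k>0$ are identified with functions of $\lambda\in\R$, and such a function is called Schwartz if it is Schwartz in $\lambda$. Direct computation gives
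\begin{equation}\label{eq:k}
k-k^*=\lambda,\quad \frac k{k^*}=e^{2\lambda},\quad k+k^*=\lambda\coth\lambda,\quad
\ell'=\frac{d\ell}{d\lambda}=\frac{\nu^*}\lambda=1+\frac1\lambda-\coth\lambda .
\end{equation}
Thus $\ell'\approx(1+\lambda_+)^{-1}$, $|\ell^{(m)}|\lesssim_m\ell'$ for $m\ge1$, and $\nu^*/\nu=-\ell'(\lambda)/\ell'(-\lambda)$. In particular $\rho$ is Schwartz if and only if $r$ is, and $E(k)=E(k^*)\in\R$. For $\zeta\in\C_+$, $E(\zeta)$ is real exactly when $\zeta\in\Gamma$. There $\zeta=|\zeta|e^{2i\kappa}$, $2|\zeta|>1$ and $\real\zeta<\frac12$, so $E>0$. By its limits at the two ends, $E$ maps $\Gamma$ onto $(0,\infty)$.

\section{Estimates on the Green's function}\label{sec:green}

In this section we bound $G$ uniformly on the closed lower half plane. We write $d=\min(1,|1-2\zeta|)$ and use the factorization $p=(1-e^{-2\xi})(Z(\xi)-\zeta)$.

\begin{lemma}\label{lem:p}
Let $\imag\zeta\le0$ and $\xi=s+i\beta$ with $0<\beta\le\frac\pi2$. Then $p(\xi,\zeta)\ne0$. If $\beta\le1$, then $|p(\xi,\zeta)|\gtrsim\beta(\beta+d)$. If $\beta\le1$ or $\beta=\frac\pi2$, then $|Z(\xi)-k|\gtrsim\beta$ for all $k\ge\frac14$.
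\end{lemma}

\begin{proof}
Let $\sigma=\frac{\sin2\beta}{2\beta}\in[0,1)$. Since $\cos2\beta\le\sigma$,
\begin{align*}
|1-e^{-2\xi}|^2\imag Z(\xi)&=\beta-e^{-2s}(s\sin2\beta+\beta\cos2\beta)\\
&\ge\beta\big[(1-\sigma)+\sigma\big(1-e^{-2s}(1+2s)\big)\big]>0 .
\end{align*}
Hence $p\ne0$. If $\beta\le1$, the bracket is $\gtrsim|\xi|^2$ for $|s|\le1$ and $\gtrsim1+e^{-2s}$ for $|s|\ge1$. Therefore $|p|\gtrsim\beta\min(1,|\xi|)$. This is $\gtrsim\beta(\beta+d)$ unless $|\xi|\ll d$. In that case $|Z(\xi)-\zeta|\ge d/4$ because $Z(0)=\frac12$, and again $|p|\gtrsim\beta d$. For the last claim, the display gives $\imag Z\gtrsim\beta$ when $s\ge-3$, while $|Z|\le\frac18$ when $s\le-3$.
\end{proof}

By Cauchy's theorem, the improper integral defining $G(x,\zeta)$, $x\ne0$, does not depend on $\beta$. The Fourier transform of $e^{\pi x/2}G$ is the reciprocal of
\begin{equation}\label{eq:diss}
p(s+\tfrac{i\pi}2,\zeta)=s+\tfrac{i\pi}2-\zeta(1+e^{-2s}),\qquad\text{and}\quad \imag p(s+\tfrac{i\pi}2,\zeta)\ge\tfrac\pi2 .
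\end{equation}

\begin{proposition}\label{prop:G}
Uniformly for $\imag\zeta\le0$,
\begin{equation}\label{eq:G}
\|e^{\pi x/2}G(x,\zeta)\|_{L^2_x}\lesssim1,\qquad |G(x,\zeta)|\lesssim\min(|x|,d^{-1})\quad(x\le-1).
\end{equation}
The map $\zeta\mapsto e^{\pi x/2}G\in L^2$ is continuous on $\overline{\C_-}$, is holomorphic in $\C_-$, and extends holomorphically to a disc about $\frac12$. Uniformly for $k\ge\frac14$,
\begin{equation}\label{eq:dG}
\|e^{\pi x/2}\partial_k^mG(x,k)\|_{L^2_x}\lesssim_m1,\qquad |\partial_k^mG(x,k)|\lesssim_m|x|^{m+1}\quad(x\le-1).
\end{equation}
\end{proposition}

\begin{proof}
For the $L^2$ bound we use a change of variables from \cite[Section 4]{PW}. Let $\mu=\real\zeta$ and $g(s)=s-\mu(1+e^{-2s})$. We must bound $\int(1+g^2)^{-1}ds$. The function $g$ is at most two-to-one, and $|g'|=|1+2\mu e^{-2s}|\ge\frac12$ outside an interval of length $2$, so the bound follows. If $|s|\ge A\gg1+|\zeta|$, then either $|g|\ge|s|/2$ or $|g'|\ge A/2$, so this region contributes $O(1/A)$. Dominated convergence on $|s|\le A$ gives continuity, also at $\zeta=0$, and Morera's theorem gives holomorphy. The extension near $\frac12$ exists because $|Z(s+\frac{i\pi}2)-\frac12|\gtrsim1$.

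For the pointwise bound, let $F(s)$ be a quotient of polynomials in $(s,e^{-2s})$ of degree at most $n$, with nonvanishing denominator. By Rolle's theorem, each of $\real F$ and $\imag F$ is constant or takes every value at most $C_n$ times. Hence $\int|F'|\lesssim_n\sup|F|$. For $x\le-1$, we take $\beta=1/|x|$ and $F(s)=1/p(s+i\beta,\zeta)$, and integrate by parts once. Lemma \ref{lem:p} gives $|G(x,\zeta)|\lesssim\beta\sup|F|\lesssim(\beta+d)^{-1}$.

Finally, $\partial_k^m(1/p)=m!\,p^{-1}(Z(\xi)-k)^{-m}$. The same two arguments and the last claim of Lemma \ref{lem:p} give \eqref{eq:dG}.
\end{proof}

For $\imag\zeta\ge0$, the left Green's function is $G_L(x,\zeta)=\overline{G(-x,\bar\zeta)}$. It equals the integral in \eqref{eq:N} taken over $\R-i\beta$. For real $k\neq\frac12$, the real zeros of $p(\cdot,k)$ are $0$ and, if $k>0$, also $\lambda$. The residue theorem and the identity $p(\xi+\lambda,k)=p(\xi,k^*)$ give
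\begin{equation}\label{eq:GLG}
G_L(x,k)-G(x,k)=\frac i\nu+\frac{ie^{i\lambda x}}{\nu^*},\qquad G(x,k)=e^{i\lambda x}G(x,k^*)\qquad(k>0).
\end{equation}
The second identity also holds for $G_L$. For $k\le0$ we have $G_L-G=i/\nu$.

\section{Jost solutions for large potentials}\label{sec:jost}

We now invert $I-K_u(\zeta)$, where $K_u(\zeta)m=G(\cdot,\zeta)*(um)$ and $\imag\zeta\le0$. For a weight $w$, let $Y_w$ be the space of continuous $m$ with $\|m\|_w=\sup|m|/w<\infty$. We use
\[
w_0=1+x_-,\qquad w_1=(1+x_-)e^{-\pi x_+/2}.
\]

\begin{lemma}\label{lem:K}
There is an absolute constant $C_0$ such that, for complex $v\in L^1_1\cap L^2$ and $w\in\{w_0,w_1\}$, we have $\|G*(vw)\|_w\le C_0\|v\|_{\X}$. In particular $\|K_v\|_{Y_w\to Y_w}\le C_0\|v\|_\X$. For $w=1$ the same holds with $C_0/d$ in place of $C_0$.
\end{lemma}

\begin{proof}
Consider $\int G(x-s)v(s)w(s)\,ds$. For $s\le x+1$, use $w(s)\le e^{\pi|x-s|/2}w(x)$, Cauchy-Schwarz, and the first bound in \eqref{eq:G}. For $s>x+1$, use the second bound, together with $(s-x)w(s)\le(1+|s|)w(x)$ when $w\in\{w_0,w_1\}$. The result is continuous when $v$ has compact support, hence in general by density.
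\end{proof}

\begin{proposition}\label{prop:inv}
Let $u\in\X$. Then $I-K_u(\zeta)$ is invertible on $Y_{w_0}$, with inverse bounded uniformly for $\imag\zeta\le0$. The function $N(\cdot,\zeta)=(I-K_u(\zeta))^{-1}1$ is bounded if $\zeta\ne\frac12$.
\end{proposition}

\begin{proof}
Write $u=u_0+u_1$ with $u_0$ bounded and compactly supported and $C_0\|u_1\|_\X\le\frac12$. Suppose $(I-K_u)m=g$ in $Y_{w_0}$. Then $m=m_1+m_2$, where
\[
m_1=(I-K_{u_1})^{-1}g,\qquad m_2=(I-K_{u_1})^{-1}K_{u_0}m .
\]
By Lemma \ref{lem:K}, $\|m_1\|_{w_0}\le2\|g\|_{w_0}$ and $\|m_2\|_{w_1}\lesssim\|u_0m\|_{L^2}$. Moreover $m_2=K_um_2+K_{u_0}m_1$. Put $f=e^{\pi x/2}m_2$ and $f_0=e^{\pi x/2}u_0m_1$. Then $f$ is bounded, so $uf+f_0\in L^2$, and
\[
f=(e^{\pi x/2}G)*(uf+f_0).
\]
By \eqref{eq:diss} and Plancherel's theorem, $f\in L^2$, and since $u$ is real,
\[
\tfrac\pi2\|f\|_{L^2}^2\le\imag\langle uf+f_0,f\rangle=\imag\langle f_0,f\rangle .
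\]
Hence $\|f\|_{L^2}\lesssim\|g\|_{w_0}$. This bounds $\|u_0m\|_{L^2}$, and therefore $\|m\|_{w_0}\lesssim\|g\|_{w_0}$. The constant depends only on the support and the supremum of $u_0$. It thus serves for all $\zeta$ and for all the potentials $tu$, $0\le t\le1$, and the method of continuity gives invertibility.

If $\zeta\ne\frac12$, choose the splitting with $C_0\|u_1\|_\X\le d/2$. Then $N=(I-K_{u_1})^{-1}(1+K_{u_0}N)$ is bounded.
\end{proof}

This proves Theorem \ref{thm:A}(a). By the resolvent identity, it also shows that
\begin{equation}\label{eq:approx}
u_n\to u\ \text{in}\ \X\quad\Longrightarrow\quad\sup_{\imag\zeta\le0}\|N^{u_n}(\cdot,\zeta)-N^u(\cdot,\zeta)\|_{w_0}\to0 .
\end{equation}

\begin{lemma}\label{lem:hol}
Locally uniformly in $x$, the function $N(x,\cdot)$ is continuous on $\overline{\C_-}$, is holomorphic in $\C_-$, and tends to $1$ at infinity. If $u\in C_0^\infty$, then on each bounded $x$-interval it extends holomorphically to a disc about $\frac12$.
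\end{lemma}

\begin{proof}
By \eqref{eq:approx} we may take $u\in C_0^\infty$. Let $I_0$ be a compact interval containing its support. Since $K_um$ depends only on $m|_{I_0}$, Proposition \ref{prop:inv} shows that $I-K_u(\zeta)$ is uniformly invertible on $C(I_0)$. As an operator on this space, $K_u(\zeta)$ has the continuity and holomorphy stated in Proposition \ref{prop:G}. As $\zeta\to\infty$, the reciprocal of \eqref{eq:diss} tends to zero boundedly. Hence $e^{\pi x/2}K_u1\to0$ uniformly, and $N-1=(I-K_u)^{-1}K_u1\to0$ on $I_0$.
\end{proof}

\begin{lemma}\label{lem:rec}
As $R\to+\infty$, we have in $L^2+L^\infty$
\begin{equation}\label{eq:rec}
R\,(N(x,-R)-1)\to\frac12u-\frac i2\int_x^\infty u+\frac12\big(\coth D-D^{-1}\big)u .
\end{equation}
\end{lemma}

\begin{proof}
We have $G(\cdot,-R)=-\frac i{1+2R}\chi_{(-\infty,0)}+H_R$, where
\[
\widehat{H_R}=\frac1{p(\xi,-R)}-\frac1{(1+2R)\xi}=\frac R{1+2R}\cdot\frac{2\xi-1+e^{-2\xi}}{\xi^2+R\xi(1-e^{-2\xi})}.
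\]
Thus $R\widehat{H_R}$ is nonnegative and increases to $\frac12(1+\coth\xi-\xi^{-1})\le1$. Also $\widehat{H_R}\lesssim\langle\xi\rangle^{-1}$ for $R\ge1$, so $\|H_R\|_{L^2}\to0$. It follows that $K_u(-R)\to0$ on $Y_1$, and $uN\to u$ in $L^1\cap L^2$. Now pass to the limit in $R(N-1)=RG*(uN)$.
\end{proof}

The last two terms of \eqref{eq:rec} are purely imaginary. At $\zeta=0$, equation \eqref{eq:N} reads $N=1-i\int_x^\infty uN$. These two remarks prove Theorem \ref{thm:A}(d).

For $\imag\zeta\ge0$, the left Jost solution is $M(x,\zeta)=\overline{N^{\check u}(-x,\bar\zeta)}$, where $\check u(x)=u(-x)$. It is the unique $O(1+x_+)$ solution of $M=1+G_L*(uM)$, and the results of this section carry over to it by reflection.

\section{Scattering coefficients and bound states}\label{sec:bound}

In this section we construct $\Sigma(u)$ for $u\in\X$ and show that it is admissible. For $\zeta\in\overline{\C_+}\setminus\{\frac12\}$ and $0<k\ne\frac12$, set
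\begin{equation}\label{eq:ab}
a(\zeta)=1+\frac i{1-2\zeta}\int uM(x,\zeta)\,dx,\qquad b(k)=\frac i{\nu^*}\int uM(x,k)e^{-i\lambda x}\,dx .
\end{equation}
By Section \ref{sec:jost}, $a$ is continuous, is holomorphic in $\C_+$, and obeys $|a-1|\lesssim|1-2\zeta|^{-1}$. If $u_n\to u$ in $\X$, then $(1-2\zeta)(a^{u_n}-a^u)\to0$ uniformly.

\subsection{Relations on the real line}
The next lemma follows the computations of \cite[Sections 7 and 9]{PW}. We add the symmetry of $r$, on which the inverse theory depends.

\begin{lemma}\label{lem:real}
For $k\le0$, $M=aN$ and $|a|=1$. For $0<k\ne\frac12$,
\begin{equation}\label{eq:MN}
M(x,k)=a(k)N(x,k)+b(k)e^{i\lambda x}N(x,k^*),
\end{equation}
and $|a|\ge1$. With $\rho=b/a$, we have $1-|r|^2=|a|^{-2}$ and $r^*=\bar r$.
\end{lemma}

\begin{proof}
Let $k>0$ and $e_\lambda=e^{i\lambda x}$. By \eqref{eq:GLG}, the bounded function $M$ solves $(I-K_u)M=a+be_\lambda$, while $(I-K_u)(e_\lambda N(\cdot,k^*))=e_\lambda$. This gives \eqref{eq:MN}.

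Suppose $m_1,m_2$ are bounded and $m_l=g_l+G_L*(um_l)$. Convolution with $G$ is the adjoint of convolution with $G_L$. So the identity $\langle um_1,m_2\rangle=\langle m_1,um_2\rangle$ becomes
\[
\langle um_1,g_2\rangle-\langle g_1,um_2\rangle=\frac i\nu\langle um_1,1\rangle\overline{\langle um_2,1\rangle}+\frac i{\nu^*}\langle um_1,e_\lambda\rangle\overline{\langle um_2,e_\lambda\rangle}.
\]
For $m=M(\cdot,k)$ we have $g=1$, $\langle um,1\rangle=-i\nu(a-1)$ and $\langle um,e_\lambda\rangle=-i\nu^*b$. For $m=e_\lambda M(\cdot,k^*)$ we have $g=e_\lambda$, $\langle um,1\rangle=-i\nu b^*$ and $\langle um,e_\lambda\rangle=-i\nu^*(a^*-1)$. Taking $m_1=M(\cdot,k)$ and each choice of $m_2$, we get
\[
\nu|a|^2+\nu^*|b|^2=\nu,\qquad \nu a\overline{b^*}+\nu^*b\overline{a^*}=0 .
\]
Since $\nu\nu^*<0$, the claims follow. For $k\le0$ the terms with $e_\lambda$ are absent.
\end{proof}

\subsection{\texorpdfstring{The zeros of $a$}{The zeros of a}}
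We use the Lax operator in the form given in \cite{HKV},
\[
\mathcal L=h(D)-u,\qquad h(\xi)=\xi+\tfrac12(e^{-2\xi}-1)\gtrsim\frac{\xi^2}{1+|\xi|}.
\]
As $u\in L^2$, it is self-adjoint on the domain of $h(D)$, which lies in $H^1$. For $\zeta\in\C_+$, let $\xi_0=\frac12\log(2\zeta)$. Then $p(\xi_0+s,\zeta)=h(s)+E(\zeta)$, and this has no real zero because $E(\zeta)\notin(-\infty,0]$. Let $\mathcal G_\zeta$ be the convolution kernel of $(h(D)+E(\zeta))^{-1}$. We claim that
\begin{equation}\label{eq:res}
G_L(x,\zeta)=\frac i{1-2\zeta}+e^{ix\xi_0}\mathcal G_\zeta(x);
\end{equation}
compare \cite[Section 2]{KVW}. Indeed, $E$ is injective on the convex set $\C_+$, since $\imag E'<0$. If $p(\xi,\zeta)=0$ and $0\le\imag\xi<\imag\xi_0$, then $\zeta'=\zeta-\xi=\zeta e^{-2\xi}$ lies in $\C_+$ and $E(\zeta')=E(\zeta)$, so $\xi=0$. Moving the contour from $\R-i\beta$ to $\R+\xi_0$ now gives \eqref{eq:res}.

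\begin{proposition}\label{prop:zeros}
Let $u\in\X$. The zeros $\zeta_j$ of $a$ in $\C_+$ are simple and lie on $\Gamma$, their number obeys \eqref{eq:Barg}, and $|a|\ge|B|$ on $\C_+$. There are constants $d_j\ne0$ such that
\begin{equation}\label{eq:bound}
M(x,\zeta_j)=d_je^{i\lambda_jx}N(x,\overline{\zeta_j}),\qquad a'(\zeta_j)=\frac{d_jI_j}{2i\zeta_j},
\end{equation}
where $I_j=\int e^{-2\kappa_jx}|N(x,\overline{\zeta_j})|^2dx\in(0,\infty)$.
\end{proposition}

\begin{proof}
In the first three steps we assume $u\in C_0^\infty$.

\emph{Step 1: location and simplicity.} By \eqref{eq:res}, the function $g_\zeta=e^{-ix\xi_0}(M-a)$ equals $\mathcal G_\zeta*(ue^{-ix\xi_0}M)$. It therefore lies in the domain of $\mathcal L$, depends continuously on $\zeta\in\C_+$ in $L^2$, and satisfies
\begin{equation}\label{eq:gz}
(\mathcal L+E(\zeta))g_\zeta=a(\zeta)\,ue^{-ix\xi_0}.
\end{equation}
At a zero $\zeta_j$, $g=g_{\zeta_j}$ is a nonzero eigenfunction. Hence $E(\zeta_j)$ is real, $\zeta_j\in\Gamma$, and $\xi_0-\overline{\xi_0}=\lambda_j$. As $\mathcal G_{\zeta_j}(-x)=\overline{\mathcal G_{\zeta_j}(x)}$, reflecting \eqref{eq:res} gives
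\[
G(x,\overline{\zeta_j})=-\frac i{1-2\overline{\zeta_j}}+e^{ix\overline{\xi_0}}\mathcal G_{\zeta_j}(x).
\]
So $m=e^{ix\overline{\xi_0}}g=e^{-i\lambda_jx}M(\cdot,\zeta_j)$ solves $m=d_j+K_u(\overline{\zeta_j})m$, with $d_j=i(1-2\overline{\zeta_j})^{-1}\int um$. The right side is bounded, so $m=d_jN(\cdot,\overline{\zeta_j})$ and $\|g\|_{L^2}^2=|d_j|^2I_j$. Pair \eqref{eq:gz} with $g$, divide by $\zeta-\zeta_j$, and let $\zeta\to\zeta_j$. We get
\[
\frac{1-2\zeta_j}{2\zeta_j}|d_j|^2I_j=a'(\zeta_j)\overline{\textstyle\int um}=a'(\zeta_j)\,i(1-2\zeta_j)\overline{d_j},
\]
which completes \eqref{eq:bound}.

\emph{Step 2: counting.} Any $J$ distinct zeros give $J$ distinct negative eigenvalues. On the span of the eigenfunctions, $\mathfrak q(g):=\langle h(D)g,g\rangle\le\int|u||g|^2$. Let $g^\flat$ be the part of $g$ with frequencies in $[-\Lambda,\Lambda]$. For $\Lambda$ a large multiple of $1+\|u\|_{L^2}^2$, the embedding $\dot H^{1/4}\subset L^4$ gives
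\[
\int|u||g-g^\flat|^2\le C\Lambda^{-1/2}\|u\|_{L^2}\,\mathfrak q(g)\le\tfrac14\mathfrak q(g).
\]
Hence $\mathfrak q(g)\le4\int|u||g^\flat|^2$ on the span. Choose $\mathfrak q$-orthonormal $g_1,\dots,g_{J-1}$ in the span with $g_l^\flat(0)=0$. By Bessel's inequality,
\[
\sum_l|g_l^\flat(x)|^2\le\frac1{2\pi}\int_{-\Lambda}^\Lambda\frac{|e^{ix\xi}-1|^2}{h(\xi)}\,d\xi\lesssim\Lambda|x| .
\]
Integrating against $|u|$ gives \eqref{eq:Barg}.

\emph{Step 3: the lower bound.} By Lemma \ref{lem:hol}, $a$ is meromorphic near $\frac12$. Since $|a|\ge1$ on $\R\setminus\{\frac12\}$, $1/a$ is regular at $\frac12$. Thus $B/a$ is holomorphic in $\C_+$, is continuous on $\overline{\C_+}$, and tends to $1$ at infinity. The maximum principle gives $|B/a|\le1$.

\emph{Step 4: general $u$.} Take real $u_n\in C_0^\infty$ converging to $u$ in $\X$. The zeros of $a^{u_n}$ are bounded in number and in modulus. Along a subsequence they converge to points of $\Gamma\cup\{\frac12\}$. By Hurwitz's theorem, the limits in $\Gamma$ are the zeros of $a$, with multiplicity. The Blaschke factors of the zeros tending to $\frac12$ converge to $1$ on $\C_+$. So \eqref{eq:Barg} and $|a|\ge|B|$ persist.

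By \eqref{eq:approx} and Lemma \ref{lem:hol}, the Jost solutions in \eqref{eq:bound} converge pointwise, and neither limit vanishes identically. Hence $d_j^{u_n}$ has a finite nonzero limit. Using the bound on $N$ for $x>0$ and the bound on $M$ for $x<0$, we see that the integrands of $I_j^{u_n}$ are $O(e^{-\kappa_j|x|})$ uniformly for large $n$. So \eqref{eq:bound} persists, and $a'(\zeta_j)\ne0$.
\end{proof}

The next statement is not needed later, but it identifies the $\zeta_j$ with the bound states.

\begin{proposition}
For $u\in\X$, the negative eigenvalues of $\mathcal L$ are simple and are exactly the numbers $-E(\zeta_j)$.
\end{proposition}

\begin{proof}
By \eqref{eq:res} and \eqref{eq:bound}, $g=e^{-ix\xi_0}M(\cdot,\zeta_j)$ decays exponentially and solves $g=\mathcal G_{\zeta_j}*(ug)$, so it is an eigenfunction. Conversely, let $\mathcal Lg=-E(\zeta)g$ with $g\ne0$, $\zeta\in\Gamma$ and $\kappa=\imag\zeta$. By \eqref{eq:G}, \eqref{eq:res} and symmetry, $e^{\kappa|x|}\mathcal G_\zeta\in L^2+L^\infty$. Split $u=u_0+u_1$ as before. For $u_1$ small, $f\mapsto\mathcal G_\zeta*(u_1f)$ is a contraction on both $L^\infty$ and $e^{-\kappa|x|}L^\infty$. Hence $g=O(e^{-\kappa|x|})$. Then $m=e^{ix\xi_0}g$ is bounded and solves $m=\gamma+G_L*(um)$, with $\gamma=-i(1-2\zeta)^{-1}\int um$. So $m=\gamma M$ and $\gamma=-\gamma(a(\zeta)-1)$, which forces $a(\zeta)=0$.
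\end{proof}

\subsection{The scattering data}
\begin{definition}\label{def:data}
For $u\in\X$, $\Sigma(u)$ consists of $\rho=b/a$, the zeros $\zeta_j$ of $a$, and $C_j=2|\zeta_j|/I_j$.
\end{definition}

For small $u$ these are the data of \cite{PW}. The constants $C_j$ are written differently there, but in both cases they are the ones that appear in (iii).

\begin{proof}[Proof of Theorem \ref{thm:A}(b)]
It remains to show $\rho\in L^2$. Since $|r|\le1$, $\rho$ is bounded on $(0,1)$. The function $\Psi=i\log(a/B)$ has nonnegative imaginary part on $\C_+$ and is $O(1/|\zeta|)$ at infinity. By the Herglotz representation, $\Psi(\zeta)=\int(k-\zeta)^{-1}d\mu(k)$ for a finite positive measure $\mu$. Off the point $\frac12$ we have $d\mu=\frac1\pi\log|a|\,dk$, so $\mu$ is supported in $[0,\infty)$. By \eqref{eq:ab} and Lemma \ref{lem:rec}, $\Psi(-R)=\alpha/R+O(R^{-2})$ for some $\alpha$. Necessarily $\alpha=\mu(\R)$, and then
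\[
\int\frac{kR}{k+R}\,d\mu=R^2\Big(\frac\alpha R-\Psi(-R)\Big)=O(1).
\]
Thus $\int k\,d\mu<\infty$. For $k\ge1$ we have $|\rho|^2\lesssim k|r|^2\le2k\log|a|$, and the claim follows.
\end{proof}

\begin{proposition}\label{prop:dirS}
If $u\in\Sch$ is real, then $\Sigma(u)\in\mathfrak D$.
\end{proposition}

\begin{proof}
Let $a_1(k)$ and $b_1(k)$ be the two integrals in \eqref{eq:ab}, and let $k\ge\frac14$. By \eqref{eq:dG}, $K_u(k)$ has $m$ bounded $k$-derivatives as an operator on $Y_w$, $w=\langle x\rangle^{m+2}$. It maps $Y_w$ into $Y_{w_0}$, so $I+(I-K_u)^{-1}K_u$ is a uniformly bounded inverse of $I-K_u$ on $Y_w$. Hence the $k$-derivatives of $N$, and likewise of $M$, are polynomially bounded in $x$, uniformly in $k$. So $a_1$ and $b_1$ have bounded derivatives of all orders.

Next, $N(\cdot+s,k)=(I-K_{u(\cdot+s)})^{-1}1$. Differentiating in $s$ bounds each $\partial_x^mN$ in $Y_{w_0}$, uniformly in $k$, and similarly for $M$. Integration by parts shows that $b_1$ decreases rapidly as $k\to\infty$. By interpolation, so do its derivatives.

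Note that $a_1(\frac12)=b_1(\frac12)$. If this number is $0$, then $a$ and $b$ are smooth at $\frac12$, and $|r(0)|<1$ by Lemma \ref{lem:real}. Otherwise the formulas
\[
\rho=\frac\nu{\nu^*}\,\frac{ib_1}{\nu+ia_1},\qquad 1-|r|^2=\frac{\nu^2}{|\nu+ia_1|^2}
\]
show that $\rho$ is smooth at $\frac12$ and that we are in the generic case. The symmetry $r^*=\bar r$ covers $k<\frac14$.
\end{proof}

\section{The Riemann-Hilbert problem}\label{sec:RH}

In this section we prove uniqueness for all admissible data and finish the proof of Theorem \ref{thm:A}. For later use we let the space variable be complex.

\begin{definition}
Let $z=x+iy\in\overline S$ and $\gamma\in\C$. Problem $\RH(z,\gamma)$ is problem (i)--(iv) with three changes. We replace $x$ by $z$, and the limit $1$ by $\gamma$. In (i), instead of boundedness of $W$, we require that $\min(1,|\zeta|)^{y/2}W$ be bounded away from the poles and that $\zeta W(\zeta)\to0$ as $\zeta\nearrow0$.
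\end{definition}

\begin{lemma}\label{lem:rep}
Let $W$ satisfy conditions (i) and (iv) of $\RH(z,\gamma)$, with residues $A_j$ and jump $f=W_+-W_-$. If $f/(1+k)\in L^1(dk)$, then
\begin{equation}\label{eq:rep}
W(\zeta)=\gamma+\sum_j\frac{A_j}{\zeta-\zeta_j}+\Ca f(\zeta).
\end{equation}
\end{lemma}

\begin{proof}
By normal families, the limits of $W$ at $\infty$ and of $\zeta W$ at $0$ are the same along every ray in $\C\setminus[0,\infty)$. Apply Cauchy's formula on a slit annulus, and use dominated convergence on its two circles.
\end{proof}

By \eqref{eq:k}, the symmetry $r^*=\bar r$ says that $(\rho\ell')^*=\overline{\rho\ell'}$. Hence
\begin{equation}\label{eq:sym}
\int\rho\,g^*\,d\ell=\int\bar\rho\,g\,d\ell,\qquad\int|\rho|\,g^*\,d\ell=\int|\rho|\,g\,d\ell,\qquad\rho\rho^*=|r|^2\le1 .
\end{equation}
It follows that $v\mapsto\rho e^{i\lambda x}v^*$ is a self-adjoint contraction on $L^2(d\ell)$. It also follows that $\int|\rho|\,d\ell=2\int_{1/2}^\infty|\rho|\,dk/k<\infty$.

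\begin{lemma}\label{lem:id}
Let $W$ solve $\RH(z,\gamma)$, and let $g=1$ or $g=E$. Put
\[
\mathcal I_g(s)=\int_0^\pi\zeta^yg(\zeta)W(\zeta)\overline{W(\bar\zeta)}\Big|_{\zeta=se^{i\theta}}d\theta .
\]
For $R$ large and $\eps=R^*$,
\begin{equation}\label{eq:id}
e^{i\pi(y-1)}\int_\eps^R|W(-s)|^2g(-s)s^{y-1}\,ds+\Xi_g=i\mathcal I_g(\eps)-i\mathcal I_g(R),
\end{equation}
where $\Xi_g$ is real and $\Xi_1\ge0$.
\end{lemma}

\begin{proof}
Integrate $\zeta^{y-1}g(\zeta)W(\zeta)\overline{W(\bar\zeta)}$ around $\{\zeta\in\C_+\mid\eps<|\zeta|<R\}$. Let $v=k^{y/2}W_-$. Since $e^{-\lambda y}=(k^*/k)^{y/2}$ and $\zeta_j=|\zeta_j|e^{\lambda_j}$, conditions (ii) and (iii) give \eqref{eq:id} with
\[
\Xi_g=\int_{\eps<k<R}g\,(v+\rho e^{i\lambda x}v^*)\bar v\,d\ell+2\pi\sum_jC_je^{-2\kappa_jx}|\zeta_j|^{y-1}g(\zeta_j)|W(\overline{\zeta_j})|^2 .
\]
The interval $(\eps,R)$ and the real function $g(k)$ are invariant under $*$, and $g(\zeta_j)$ is real. So the claims follow from \eqref{eq:sym}.
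\end{proof}

\begin{proposition}[Vanishing lemma]\label{prop:van}
Let $\Sigma$ be admissible, let $x\in\R$, and let $W$ solve $\RH(x,\gamma)$. Then $W(0)=\lim_{\zeta\nearrow0}W(\zeta)$ exists and $|W(0)|=|\gamma|$. If $\gamma=0$, then $W\equiv0$.
\end{proposition}

\begin{proof}
The jump obeys $|f|\lesssim|\rho|$, so it lies in $L^1(d\ell)\cap L^2(dk)$. By \eqref{eq:rep}, $W$ has the same limit $W(0)$ along every ray. Take the imaginary part of \eqref{eq:id} with $y=0$ and $g=1$, and let $R\to\infty$. This gives $|W(0)|=|\gamma|$.

Now let $\gamma=0$, so that $W(0)=0$, and take $g=E$. On the negative axis $\imag E=\frac\pi2$. The imaginary part of \eqref{eq:id} therefore gives
\begin{equation}\label{eq:van}
\frac\pi2\int_\eps^R|W(-s)|^2\frac{ds}s\le|\mathcal I_E(\eps)|+|\mathcal I_E(R)|\lesssim|\log\eps|\,\mathcal M(\eps)+R\,\mathcal M(R),
\end{equation}
where $\mathcal M(s)=\int_0^{2\pi}|W(se^{i\theta})|^2d\theta$. We show that the right side tends to zero along a sequence.

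In each half plane $\Ca f$ is an $\HH^2$ function, and arc length on a ray is a Carleson measure with a constant independent of the ray. Hence $\mathcal M$ is integrable near $\infty$, and $R\mathcal M(R)\to0$ along a sequence $R\to\infty$.

Next, $W_-\in L^2(dk)\cap L^\infty$ and $\log(2+1/k^*)\lesssim1+k$. By \eqref{eq:sym},
\[
\int|f|\log(2+1/k)\,d\ell\lesssim\int|\rho||W_-|(1+k)\frac{dk}k<\infty .
\]
Subtracting $W(0)=0$ from \eqref{eq:rep} and using $|k-\eps e^{i\theta}|\ge(k+\eps)\sin\frac\theta2$, we get
\[
|W(\eps e^{i\theta})|\lesssim\frac{\eta(\eps)}{\sin(\theta/2)},\qquad\eta(\eps)=\eps+\int\frac\eps{k+\eps}|f|\,d\ell .
\]
Since $W$ is also bounded near $0$, $\mathcal M(\eps)\lesssim\eta(\eps)$. Finally $\eps|\log\eps|/(k+\eps)\lesssim\log(2+1/k)$, so $|\log\eps|\,\eta(\eps)\to0$ by dominated convergence. By \eqref{eq:van}, $W$ vanishes on the negative axis, and hence everywhere.
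\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}(c)]
Define $N=M/a$ in $\C_+$. By Lemma \ref{lem:real}, this continues $N$ across the negative axis and gives (ii). Condition (i) follows from Proposition \ref{prop:inv} and $|a|\ge|B|$. Condition (iii) follows from \eqref{eq:bound}, because $2\zeta_j/I_j=C_je^{\lambda_j}$. Lemma \ref{lem:hol} and $a\to1$ give the limit at infinity. Uniqueness is Proposition \ref{prop:van}.
\end{proof}

Thus $\Sigma(u)$ determines $N(x,0)$, and hence $u$. Theorem \ref{thm:A} is proved.

\section{The inverse problem in the Schwartz class}\label{sec:inv}

We now start from data instead of a potential. In Section \ref{ss:solve} we assume only that $\Sigma$ is admissible and $r$ is Schwartz. The other conditions defining $\mathfrak D$ enter in Section \ref{ss:left}, where they give decay as $x\to-\infty$.

\subsection{Solvability on the closed strip}\label{ss:solve}
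In the variable $\lambda$, the operator $\Ca$ differs from the Cauchy operator of the line by a smooth kernel.

\begin{lemma}\label{lem:C}
Let $0\le y\le2$, $\phi\in L^1\cap L^2(d\lambda)$, and $U=\Ca[k^{-y/2}\phi]$. Then
\begin{equation}\label{eq:Cl}
k^{y/2}U_\pm=\pm P_\pm\phi+\int\mathcal E_y(\lambda,\mu)\phi(\mu)\,d\mu ,
\end{equation}
where $P_\pm$ act in $\lambda$, and $\mathcal E_y$ and all its derivatives are bounded uniformly in $y$. If $\phi$ is Schwartz, then $|\zeta|^{y/2}U$ and $\zeta U$ are bounded, and $\zeta U$ has a limit as $\zeta\to-\infty$. If also $y>0$, then $|\zeta|^{y/2}U\to0$ as $\zeta\to0$ along each ray.
\end{lemma}

\begin{proof}
With $\tau=\ell(\mu)-\log\zeta$ and $|\arg\zeta|\le\pi$,
\begin{equation}\label{eq:ker}
\zeta^{y/2}U(\zeta)=\frac1{2\pi i}\int\frac{e^{-y\tau/2}}{1-e^{-\tau}}\,\phi(\mu)\ell'(\mu)\,d\mu .
\end{equation}
The function $e^{-y\tau/2}(1-e^{-\tau})^{-1}-\tau^{-1}$ is holomorphic and uniformly bounded for $|\imag\tau|\le\pi$, so its derivatives are bounded on $\R$. Moreover
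\[
\frac{\ell'(\mu)}{\ell(\mu)-\ell(\lambda)}-\frac1{\mu-\lambda}=\partial_\mu\log\int_0^1\ell'(\lambda+s(\mu-\lambda))\,ds ,
\]
which is bounded with all derivatives because $|\ell^{(m)}|\lesssim_m\ell'$. The Plemelj formula now gives \eqref{eq:Cl}.

A Schwartz $\phi$ lies in $L^1\cap H^1$ as a function of $\ell$, so \eqref{eq:ker} is bounded. The limit at $0$ follows by dominated convergence. The claims on $\zeta U$ follow from the case $y=0$, since $\zeta U=\Ca[k^{1-y/2}\phi]-\frac1{2\pi i}\int k^{1-y/2}\phi\,d\ell$ and $k^{1-y/2}\phi$ is Schwartz.
\end{proof}

We rewrite $\RH(z,\gamma)$ as an equation for $\bv=(v,(v_j))=(k^{y/2}W_-,(W(\overline{\zeta_j})))$. In the variable $\lambda$, let
\[
\cH=L^2_{-2}\oplus\C^J,\qquad\cH'=L^2_2\oplus\C^J,\qquad\mathcal B^m=C_b^m\oplus\C^J .
\]
Put $\be=(k^{y/2},(1,\dots,1))\in\cH$. Define $\bR:\cH\to\cH'$ and $\bC:\cH'\to\cH$ by
\begin{align*}
\bR\bv&=\big(\rho e^{i\lambda x}v^*,\ (iC_je^{\lambda_j(1+iz)}v_j)\big),\\
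\bC(\phi,(A_j))&=\big(k^{y/2}U_-,\ (U(\overline{\zeta_j}))\big),\qquad U=\sum_j\frac{A_j}{\zeta-\zeta_j}+\Ca[k^{-y/2}\phi],
\end{align*}
and let $\bT=\bC\bR$. The operator $\bC$ is the sum of $-P_-$, acting on the first component, and a block integral operator. The kernels of its blocks are $\mathcal E_y$, $k^{y/2}/(k-\zeta_j)$, $k^{1-y/2}\ell'/(2\pi i(k-\overline{\zeta_j}))$, and constants. All of these are bounded with all derivatives, uniformly in $y$.

\begin{lemma}\label{lem:T}
For each $m$ and $x_0$, uniformly for $x\ge x_0$ and $0\le y\le2$,
\[
\|\bC\bR\bC\|_{\cH'\to\mathcal B^m}+\|\bC\bR\be\|_{\mathcal B^m}\lesssim(1+x_+)^{-m}.
\]
This holds for any Schwartz $\rho$ and any complex $C_j$, with a constant controlled by the $|C_j|$ and finitely many seminorms of $\rho$.
\end{lemma}

\begin{proof}
Let $v$ be the first component of $\be$, or of $\bC\mathbf g$ with $\|\mathbf g\|_{\cH'}\le1$. Then $v^*$ is the sum of a smooth function with polynomially bounded derivatives and a function $\int_0^\infty e^{i\lambda\sigma}g(\sigma)\,d\sigma$ with $g\in L^2$. For $\chi\in C_b^\infty$ we therefore have
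\[
\psi_\chi(s):=\int e^{i\lambda s}\chi\rho v^*\,d\lambda=O\big((1+s_+)^{-n}\big)\quad\text{for every }n .
\]
Indeed, the first part contributes a Schwartz function of $s$, and the second contributes $\int_0^\infty\widehat{\chi\rho}(-s-\sigma)g(\sigma)\,d\sigma$. Now
\[
P_-(\rho e^{i\lambda x}v^*)=\frac1{2\pi}\int_0^\infty e^{-i\lambda s}\psi_1(x+s)\,ds .
\]
The smooth kernels of $\bC$ and their derivatives, applied to $\rho e^{i\lambda x}v^*$, give terms $\psi_\chi(x)$ with $\chi$ in a bounded subset of $C_b^\infty$. The discrete components of $\bR$ are $O(e^{-2\kappa_jx})$. Each of these terms obeys the stated bound.
\end{proof}

\begin{proposition}\label{prop:solve}
For all $z\in\overline S$ and $\gamma\in\C$, $\RH(z,\gamma)$ has exactly one solution, namely $\gamma W(z,\cdot)$, where $W(z,\cdot)$ denotes the solution for $\gamma=1$. Put $W_1(z)=\lim_{\zeta\to-\infty}\zeta(W(z,\zeta)-1)$.
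\begin{enumerate}[(a)]
\item $W$ has the form \eqref{eq:rep} with $f=k^{-y/2}\phi$, where $\phi\in\Sch$ and the $A_j$ depend smoothly on $x$.
\item For $\zeta<0$, $W(\cdot,\zeta)$ and $W_1$ are continuous on $\overline S$ and holomorphic in $S$.
\item As $x\to+\infty$, the functions $W(z,\zeta)-1$ for $\zeta<0$, $W_1(z)$, and $W(x,0)-1$ decrease rapidly with all $x$-derivatives, uniformly in $y$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:rep}, a solution of $\RH(z,\gamma)$ is determined by its vector $\bv\in\cH$, and
\begin{equation}\label{eq:int}
\bv=\gamma\be+\bT\bv .
\end{equation}
Conversely, a solution of \eqref{eq:int} satisfies
\begin{equation}\label{eq:it}
\bv=\gamma\be+\gamma\bT\be+(\bC\bR\bC)\bR\bv .
\end{equation}
By Lemma \ref{lem:T}, $(\phi,(A_j))=\bR\bv$ has $\phi\in\Sch$. By Lemma \ref{lem:C}, formula \eqref{eq:rep} then defines a solution of $\RH(z,\gamma)$. The embedding $\mathcal B^1\subset\cH$ is compact, so $\bT^2$ is compact and the Fredholm alternative holds for $I-\bT$. It remains to show that a solution $V$ of $\RH(z,0)$ vanishes.

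For $y=0$ this is Proposition \ref{prop:van}. For $0<y<2$, use \eqref{eq:id} with $g=1$. Its right side tends to $0$ by Lemma \ref{lem:C}. Since $\Xi_1\ge0$ and $|\pi(y-1)|<\pi$, both terms on the left tend to $0$, so $V=0$. For $y=2$, the relations $k=e^{2\lambda}k^*$ and $\zeta_j=e^{2\lambda_j}\overline{\zeta_j}$ and Lemma \ref{lem:C} show that $\zeta V$ solves $\RH(x,\gamma')$ for some $\gamma'$. It vanishes at $\zeta=0$. Proposition \ref{prop:van} gives first $\gamma'=0$ and then $V=0$.

The map $x\mapsto\rho e^{i\lambda x}\in\Sch$ is smooth. So $\bv=(I-\bT)^{-1}\be$ is smooth in $x$ with values in $\cH$. By \eqref{eq:it} and Lemma \ref{lem:T}, $\bv-\be$ is smooth with values in each $\mathcal B^m$. This proves (a).

For (b), multiply the first components in $\cH$ and $\cH'$ by the unimodular function $k^{-ix/2}$. This deletes $e^{i\lambda x}$ from $\bR$, and replaces $y$ by $-iz$ in $\be$, in $\bC$, and in $f=k^{-y/2}\phi$. By \eqref{eq:ker}, the new $\bC$ is $-P_-$ plus an operator whose kernel is bounded, locally uniformly in $z\in\overline S$. The kernel is pointwise continuous in $z\in\overline S$ and holomorphic in $S$. Bounded kernels are Hilbert-Schmidt from $\cH'$ to $\cH$, so by dominated convergence these properties hold in operator norm. They pass to the solution of \eqref{eq:int}, and then to $W$ and $W_1$.

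For (c), note that $\bT$ and its $x$-derivatives are bounded for $x\ge0$, and that $\|\bT^2\|\le\frac12$ for large $x$. So $(I-\bT)^{-1}=(I+\bT)(I-\bT^2)^{-1}$ and its derivatives are bounded there. By Lemma \ref{lem:T}, $\bv-\be=(I-\bT)^{-1}\bT\be$ decreases rapidly in $\cH$ with all derivatives. The same is then true of the $A_j$, and of $\int\chi\phi\,d\lambda$ for smooth $\chi$ with polynomially bounded derivatives. Each function in (c) is a linear combination of such terms.
\end{proof}

\subsection{The reflected problem}\label{ss:left}
From now on $\Sigma\in\mathfrak D$. Guided by \cite[Section 9]{PW}, we define
\[
q=-\log(1-|r|^2)\ge0,\qquad a=Be^{\Ca q}.
\]
Then $a(\zeta)\overline{a(\bar\zeta)}=1$, $a_-=(1-|r|^2)a_+$, and $|a_+|=|a_+^*|=e^{q/2}$. The function $q$ is the sum of a Schwartz function and an integrable function supported near $k=\frac12$. So $a(0)=\lim_{\zeta\nearrow0}a(\zeta)$ exists. Also, by Lemma \ref{lem:C}, $\zeta(a-1)$ is bounded near infinity and has a limit as $\zeta\to-\infty$.

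On $\C_+$, $\real\Ca q$ is the Poisson integral of $q/2$. If $|r(0)|<1$, then $q$ is bounded, and so is $a$ on $\C_+$. In either case of \eqref{eq:thr} we have $q\le C+\log(1+(k-\frac12)^{-2})$, and hence
\begin{equation}\label{eq:abd}
1\le|e^{\Ca q(\zeta)}|\lesssim1+|\zeta-\tfrac12|^{-1}\qquad(\zeta\in\C_+).
\end{equation}

\begin{lemma}\label{lem:left}
The data $\tilde\rho=-\overline{\rho\,a_+/a_+^*}$, $\zeta_j$, $\tilde C_j=(C_j|a'(\zeta_j)|^2)^{-1}$ are admissible, and $\tilde\rho$ is Schwartz. The solution of $\RH(z,1)$ for these data is
\begin{equation}\label{eq:refl}
\tilde W(z,\zeta)=\overline{a(\bar\zeta)\,W(-\bar z,\bar\zeta)} .
\end{equation}
\end{lemma}

\begin{proof}
The function $a_+/a_+^*$ is unimodular, and $*$ maps it to its conjugate. For the first claim it is therefore enough to show that it lies in $C_b^\infty$. By \eqref{eq:Cl}, $(\Ca q)_+-P_+q\in C_b^\infty$. This suffices when $|r(0)|<1$, as $q$ is then Schwartz. In the generic case $q-\log(1+\lambda^{-2})$ lies in every Sobolev space $H^m$, and $P_+\log(1+\lambda^{-2})=\log(1+i/\lambda)$. Thus $a_+=(1+i/\lambda)Be^g$ with $g\in C_b^\infty$, and
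\[
\frac{a_+}{a_+^*}=\frac{\lambda+i}{\lambda-i}\,\frac B{B^*}\,e^{g-g^*}\in C_b^\infty .
\]

Let $V=aW(z,\cdot)$. Its only possible poles are the $\overline{\zeta_j}$. In the generic case $\rho(\frac12)=-1$, so (ii) gives $W_+(\frac12)=0$. Since the jump of $W$ is smooth, $W=O(|\zeta-\frac12|)$ near $\frac12$ in $\C_+$. By \eqref{eq:abd}, $V$ obeys the bounds in (i) in both cases.

Combining (ii) at $k$ and at $k^*$ gives $W_+-\rho e^{i\lambda z}W_+^*=(1-|r|^2)W_-$. Multiplying by $a_+$, we get
\[
V_-=V_+-\rho\,\frac{a_+}{a_+^*}\,e^{i\lambda z}V_+^* .
\]
Also $V(\zeta_j)=ia'(\zeta_j)C_je^{\lambda_j(1+iz)}W(\overline{\zeta_j})$ and $\Res_{\overline{\zeta_j}}V=W(\overline{\zeta_j})/\overline{a'(\zeta_j)}$, so
\[
\Res_{\overline{\zeta_j}}V=-i\tilde C_je^{-\lambda_j(1+iz)}V(\zeta_j).
\]
Replacing $z$ by $-\bar z$ and conjugating the last two displays gives (ii) and (iii) for \eqref{eq:refl}.
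\end{proof}

We apply Proposition \ref{prop:solve}(c) to both $W$ and $\tilde W$. It follows that $W_1$ and $W(\cdot,\zeta)$, $\zeta<0$, are bounded on $\overline S$, and that $\partial_xW(x,0)$ is Schwartz in $x$.

\subsection{Recovery of the potential}
\begin{proof}[Proof of Theorem \ref{thm:B}]
By Theorem \ref{thm:A} and Propositions \ref{prop:dirS} and \ref{prop:solve}, only surjectivity remains. Let $\Sigma\in\mathfrak D$. In terms of $\psi=e^{-i\zeta z}W$, conditions (ii) and (iii) read
\begin{equation}\label{eq:psi}
\psi_+-\psi_-=\rho\psi_-^*,\qquad\Res_{\zeta_j}\psi=iC_je^{\lambda_j}\psi(\overline{\zeta_j}).
\end{equation}
These relations do not involve $z$. They are preserved under multiplication by $\zeta e^{-2\zeta}$, which takes equal values at $k,k^*$ and at $\zeta_j,\overline{\zeta_j}$. So $D\psi(x)+\zeta e^{-2\zeta}\psi(x+2i)$ satisfies \eqref{eq:psi}. Equivalently,
\[
F=DW(x,\zeta)-\zeta W(x,\zeta)+\zeta W(x+2i,\zeta)
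\]
satisfies (ii) and (iii). By Lemma \ref{lem:C} and Proposition \ref{prop:solve}(a), $F$ solves $\RH(x,u(x))$, where we define
\begin{equation}\label{eq:u}
u(x)=W_1(x+2i)-W_1(x).
\end{equation}
Uniqueness gives $F=uW$. Letting $\zeta\nearrow0$, we get $DW(x,0)=uW(x,0)$. Since $|W(x,0)|=1$ by Proposition \ref{prop:van}, and $\partial_xW(x,0)$ is Schwartz, $u$ is real and Schwartz.

Fix $\zeta<0$. The function $W(\cdot,\zeta)$ is bounded and continuous on $\overline S$ and holomorphic in $S$. Shifting the contour against test functions shows that the Fourier transform of $W(\cdot+2i,\zeta)$ is $e^{-2\xi}\widehat W$. So $F=uW$ becomes $p\widehat W=\widehat{uW}$ in the sense of distributions. By the formula for $G$ in the proof of Lemma \ref{lem:rec}, $G*(uW)$ is bounded, tends to $0$ at $+\infty$, and satisfies $p\,(G*(uW))^\wedge=\widehat{uW}$. The only real zero of $p$ is $0$, so the bounded function $W-G*(uW)$ is constant. Its limit at $+\infty$ is $1$.

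Thus $W=N^u$ for $\zeta<0$, and by analytic continuation for all $\zeta$. For $\imag\zeta\le0$, $N^u(\cdot,\zeta)$ does not vanish identically. So the data can be read off from (ii) and (iii), and $\Sigma(u)=\Sigma$.
\end{proof}

\section{Time evolution}

The same uniqueness argument, applied to the time derivative, produces the equation.

\begin{proof}[Proof of Theorem \ref{thm:C}]
The function $\omega$ is odd and smooth with polynomially bounded derivatives. So $\Sigma(t)\in\mathfrak D$, and $t\mapsto\rho e^{it\omega}\in\Sch$ is smooth. The function $a$ of Section \ref{ss:left} does not depend on $t$, so the reflected data are smooth in $t$ as well. The proofs of Proposition \ref{prop:solve}(a) and (c) then apply to $t$-derivatives in the same way as to $x$-derivatives, locally uniformly in $t$. Hence $u\in C^\infty(\R;\Sch)$.

By \eqref{eq:k}, $\omega=(k^2-k)-(k^{*2}-k^*)$. Similarly $(\zeta_j^2-\zeta_j)-(\overline{\zeta_j}^2-\overline{\zeta_j})=-\lambda_jc_j$. So $\psi=e^{-i\zeta x-i(\zeta^2-\zeta)t}W$ satisfies \eqref{eq:psi} with the data of $u_0$, and so does $(\partial_t+iD^2+iD)\psi$. By Lemma \ref{lem:C} and uniqueness,
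\[
W_t-iW_{xx}+(1-2\zeta)W_x=-2(\partial_xW_1)W .
\]
The right side of \eqref{eq:rec} equals $-W_1$, so $-2\partial_xW_1=u_x-iTu_x$. Let $\zeta\nearrow0$, and write $W(x,0)=e^{i\Phi}$ with $\Phi_x=u$. We obtain $\Phi_t+u+u^2+Tu_x=0$, and the $x$-derivative of this is \eqref{ILW}.

The difference $w$ of two solutions $u,\tilde u$ obeys $\frac d{dt}\|w\|_{L^2}^2=-\int(u+\tilde u)_xw^2$. Uniqueness follows from Gronwall's inequality.
\end{proof}

\section{Soliton resolution}\label{sec:res}

In this section we prove Theorem \ref{thm:D} by finding the limit of $W_1$ on the line $\imag z=1$ in an arbitrary moving frame. Here $L^2$, $\HH^2_\pm$ and $P_\pm$ refer to the variable $k\in\R$, and $\rho=r=0$ for $k<0$.

\subsection{A stability estimate}
Fix $(x,t)$, and let $W$ solve $\RH(x+i,1)$ with data $\Sigma(t)$. Conditions (ii) and (iii) become
\[
W_+=(1+\A)W_-,\qquad\Res_{\zeta_j}W=is_jW(\overline{\zeta_j}),
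\]
where
\[
\A w=\rho e^{-\lambda}e^{i\Theta}w^*,\qquad\Theta=x\lambda+t\omega(\lambda),\qquad s_j=C_je^{-2\kappa_j(x-c_jt)} .
\]
By \eqref{eq:sym}, $\A$ is self-adjoint on $L^2$ and $\A^2=|r|^2$. Since $e^{-2\lambda}dk=k^*\ell'\,d\lambda$, we have $\rho e^{-\lambda}\in L^2$, and similarly $\rho e^{-\lambda}\in L^1$. By Proposition \ref{prop:solve}(a), $W_--1\in\HH^2_-$ and $W_+-1\in B^{-1}\HH^2_+$. Define $\|w\|_\mp=\|(1+\A)^{\pm1/2}w\|_{L^2}$. From $\frac12(1-|r|^2)\le1+\A\le2$ we get
\begin{equation}\label{eq:norms}
\|(1+\A)w\|_+=\|w\|_-\lesssim\|w\|_{L^2}\lesssim\|w\|_+\lesssim\|e^{q/2}w\|_{L^2}.
\end{equation}

\begin{lemma}\label{lem:stab}
Let $U_--1\in\HH^2_-$ and $U_+-1\in B^{-1}\HH^2_+$. Put
\[
\eta=(1+\A)U_--U_+,\qquad\eta_j=s_jU_-(\overline{\zeta_j})+i\Res_{\zeta_j}U_+ .
\]
Then, with an absolute constant,
\[
\|W_--U_-\|_-+\|W_+-U_+\|_{L^2}\lesssim\|\eta\|_++\sum_js_j^{-1/2}|\eta_j| .
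\]
\end{lemma}

\begin{proof}
Let $\Delta_\pm=W_\pm-U_\pm$ and $\Delta_j=\Delta_-(\overline{\zeta_j})$. Then $\Delta_+=(1+\A)\Delta_-+\eta$ and $\Res_{\zeta_j}\Delta_+=i(s_j\Delta_j+\eta_j)$. Evaluating $\langle\Delta_+,\Delta_-\rangle$ by residues in $\C_+$ gives
\[
\|\Delta_-\|_-^2+2\pi\sum_js_j|\Delta_j|^2=-\langle\eta,\Delta_-\rangle-2\pi\sum_j\eta_j\overline{\Delta_j}.
\]
Cauchy-Schwarz bounds $\|\Delta_-\|_-$, and then \eqref{eq:norms} bounds $\|\Delta_+\|_{L^2}$.
\end{proof}

\subsection{Limits in moving frames}
Consider a sequence $(x_n,t_n)$ with $t_n\to+\infty$, such that
\begin{equation}\label{eq:frame}
x_n/t_n\to c\in[-\infty,\infty],\qquad x_n-c_jt_n\to b_j\in[-\infty,\infty]\quad\text{for all }j .
\end{equation}
Fix $x\in\R$. We use the notation above at the point $(x_n+x,t_n)$, and suppress the index $n$. The function $\omega'$ is even, nonnegative and analytic, and it tends to $\infty$ as $|\lambda|\to\infty$. So the set
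\[
\Omega=\{k>0\mid c+\omega'(\lambda)<0\}
\]
is invariant under $*$. It is empty if $c\ge0$, and otherwise it is either relatively compact in $(0,\infty)$ or equal to $(0,\infty)$.

\begin{lemma}\label{lem:osc}
For $g\in L^2(0,\infty)$, both $P_+(\chi_\Omega e^{i\Theta}g)$ and $P_-(\chi_{\Omega^c}e^{i\Theta}g)$ tend to $0$ in $L^2$ as $n\to\infty$. For $g\in L^1(0,\infty)$, $\int e^{i\Theta}g\to0$.
\end{lemma}

\begin{proof}
By density we may take $g\in C_0^\infty$ supported either in $\Omega$ or in the set where $c+\omega'>0$. Let $\Lambda=t_n+|x_n|$. On the support, $\Theta/\Lambda$ is bounded in $C^2$. In the first case $\partial_k\Theta\lesssim-\Lambda$ for large $n$, and one integration by parts gives $|(e^{i\Theta}g)^\wedge(s)|\lesssim(\Lambda+|s|)^{-1}$ for $s\ge0$. In the second case the same bound holds for $s\le0$. All the claims follow.
\end{proof}

We now define the limiting function. Since the $c_j$ are positive and increase with $j$, at most one $b_j$ is finite. Let
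\[
\Pi_0(\zeta)=\prod_{b_l=-\infty}\frac{\zeta-\overline{\zeta_l}}{\zeta-\zeta_l}.
\]
If no $b_j$ is finite, put $\alpha(x)=0$ and $\Pi=\Pi_0$. If $b_j$ is finite, then $\Omega$ is empty and the product runs over $l>j$. In this case put
\[
\alpha(x)=\frac{2i\kappa_j}{1+e^{2\kappa_j(x+b_j-\delta_j)}},\qquad\Pi=\Pi_0\Big(1+\frac{\alpha(x)}{\zeta-\zeta_j}\Big).
\]
Finally let $V=\Pi e^{-\Ca[\chi_\Omega q]}$. On $\R$,
\begin{equation}\label{eq:V}
V_+=(1-\chi_\Omega|r|^2)V_-,\qquad|V_+|\lesssim e^{-\chi_\Omega q/2}.
\end{equation}
As in \eqref{eq:abd}, $|V/\Pi|\le1$ on $\C_+$ and $|V/\Pi|\lesssim1+|\zeta-\frac12|^{-1}$ on $\C_-$. The function $\zeta(V-1)$ is bounded near infinity. Its limit at $-\infty$ is $V_1=\alpha(x)+\mathrm{const}$, where the constant does not depend on $x$.

The function $V$ satisfies the limits of the residue conditions. If $s_l\to0$, it has no pole at $\zeta_l$. If $s_l\to\infty$, then $V(\overline{\zeta_l})=0$. If $b_j$ is finite, then $\Res_{\zeta_j}V=i(\lim s_j)V(\overline{\zeta_j})$. This last equality follows from $\Pi_0(\overline{\zeta_j})=1/\overline{\Pi_0(\zeta_j)}$ and $2\kappa_je^{2\kappa_j\delta_j}=C_j|\Pi_0(\zeta_j)|^{-2}$.

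\begin{proposition}\label{prop:lim}
For each $x\in\R$, $W_1(x_n+x+i,t_n)\to V_1$ as $n\to\infty$.
\end{proposition}

\begin{proof}
In the generic case $1+\A$ degenerates at $k=\frac12$. To deal with this, fix $\eps\in(0,1)$ and let $\theta_\pm=(\zeta-\frac12)/(\zeta-\frac12\pm i\eps)$. We apply Lemma \ref{lem:stab} to
\begin{align*}
U_-&=\theta_-V_--B^{-1}P_-\big[B\chi_\Omega\A(\theta_-V_-)\big],\\
U_+&=\theta_+V_++\theta_+P_+\big[\theta_+^{-1}\chi_{\Omega^c}\A(\theta_+V_+)\big].
\end{align*}
The functions $\theta_-V_-$ and $\theta_+^*/\theta_+$ are bounded. So each bracket is $e^{i\Theta}$ times an $L^2$ function independent of $n$, and $U_\pm$ lie in the required spaces. By Lemma \ref{lem:osc}, with errors $o(1)$ in $L^2$,
\begin{equation}\label{eq:U}
\begin{aligned}
U_-&=(1-\chi_\Omega\A)(\theta_-V_-)+o(1),\\
U_+&=(1+\chi_{\Omega^c}\A)(\theta_+V_+)+\theta_+o(1).
\end{aligned}
\end{equation}
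Since $(1+\A)(1-\chi_\Omega\A)=(1+\chi_{\Omega^c}\A)(1-\chi_\Omega|r|^2)$, we get from \eqref{eq:V}
\[
\eta=(1+\chi_{\Omega^c}\A)\big[(\theta_--\theta_+)V_+\big]+(1+\A)o(1)+\theta_+o(1).
\]
We estimate the first term separately on $\Omega$ and $\Omega^c$, using \eqref{eq:norms} and \eqref{eq:V}. For the last term we use that $e^{q/2}\theta_+$ is bounded. This gives
\[
\limsup_n\|\eta\|_+\lesssim\|\theta_--\theta_+\|_{L^2}\lesssim\sqrt\eps .
\]
Next, $B^{-1}$ vanishes at $\overline{\zeta_l}$, so $\eta_l=s_l\theta_-(\overline{\zeta_l})V(\overline{\zeta_l})+i\theta_+(\zeta_l)\Res_{\zeta_l}V$. In each of the three cases listed before the proposition, $\limsup_ns_l^{-1/2}|\eta_l|\lesssim\eps$. Hence
\begin{equation}\label{eq:close}
\limsup_n\big(\|W_--U_-\|_-+\|W_+-U_+\|_{L^2}\big)\lesssim\sqrt\eps .
\end{equation}

By \eqref{eq:U} and Lemma \ref{lem:osc}, $U_+-\theta_+V_+\to0$ weakly. As $\eps$ is arbitrary, $W_+-V_+\to0$ weakly in $B^{-1}\HH^2_+$. Therefore $W(2i)\to V(2i)$, and the residues of $W$ converge to those of $V$.

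Apply Lemma \ref{lem:rep} to $(\zeta-\frac12)(W-1)$ at the point $2i$. With $\vartheta(k)=(k-\frac12)/(k-2i)$, it gives
\[
W_1=(2i-\tfrac12)(W(2i)-1)+\sum_j\vartheta(\zeta_j)\Res_{\zeta_j}W-\frac1{2\pi i}\int\vartheta\,(W_+-W_-)\,dk .
\]
The same formula holds for $V$. So it remains to show that $\int\vartheta\,\A W_-\to\int\vartheta(V_+-V_-)$.

By \eqref{eq:sym}, $\int\vartheta\,\A w=\langle w,\A\bar\vartheta\rangle$ for $w\in L^2$. Because $\vartheta(\frac12)=0$, \eqref{eq:norms} bounds $\|\A\bar\vartheta\|_+$ uniformly in $n$. By \eqref{eq:close}, we may thus replace $W_-$ by $U_-$ at a cost of $O(\sqrt\eps)$ in the limit. By \eqref{eq:U}, Lemma \ref{lem:osc} and \eqref{eq:V},
\[
\int\vartheta\,\A U_-\to-\int\vartheta\chi_\Omega|r|^2\theta_-V_-=\int\vartheta\theta_-(V_+-V_-).
\]
Letting $\eps\to0$ completes the proof.
\end{proof}

\subsection{Convergence of the potential}
\begin{proof}[Proof of Theorem \ref{thm:D}]
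Let $L(x)=(1+e^{\pi x})^{-1}$. Suppose $\Phi$ is bounded and continuous on $\overline S$, is holomorphic in $S$, and decreases rapidly as $\real z\to+\infty$. Cauchy's formula with the $2i$-periodic kernel $\pi/(1-e^{\pi(z-s)})$ gives
\begin{equation}\label{eq:mid}
\Phi(x+i)=\frac i2\int L(x-s)\big(\Phi(s+2i)-\Phi(s)\big)\,ds .
\end{equation}
By \eqref{eq:u}, it follows that $W_1(x+i,t)=\frac i2(L*u(\cdot,t))(x)$.

Let $(x_n,t_n)$ be any sequence with $t_n\to+\infty$. By Lemma \ref{lem:H1}, we may pass to a subsequence along which \eqref{eq:frame} holds and $u(\cdot+x_n,t_n)$ converges weakly in $H^1$, and hence pointwise, to some $u_\infty$. Let $Q=Q_{\kappa_j}(\cdot+b_j-\delta_j)$ if $b_j$ is finite, and let $Q=0$ if no $b_j$ is finite. A direct computation gives $\alpha(x+i)-\alpha(x-i)=Q(x)$. So \eqref{eq:mid}, applied to $\Phi(z)=\alpha(z-i)$, shows that $\alpha=\frac i2L*Q$.

Subtract the conclusions of Proposition \ref{prop:lim} at $x$ and at $0$. Since $L(x-s)-L(-s)$ is square integrable in $s$, we obtain
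\[
\int\big(L(x-s)-L(-s)\big)(u_\infty-Q)(s)\,ds=0\qquad\text{for all }x .
\]
Thus $L'*(u_\infty-Q)=0$. The Fourier transform of $L'$ is $-\xi/\sinh\xi$, which never vanishes, so $u_\infty=Q$. In particular $u(x_n,t_n)\to Q(0)$. This is also the limit of $\sum_jQ_{\kappa_j}(x_n-c_jt_n-\delta_j)$. Since every sequence $(x_n,t_n)$ has such a subsequence, the convergence is uniform in $x$.
\end{proof}

\appendix
\section{\texorpdfstring{A uniform $H^1$ bound}{A uniform H1 bound}}

The following consequence of the conservation laws is well known \cite{SAK,ABFS}. We include the short verification.

\begin{lemma}\label{lem:H1}
If $u\in C^1(\R;\Sch)$ is a real solution of \eqref{ILW}, then $\sup_t\|u(\cdot,t)\|_{H^1}<\infty$.
\end{lemma}

\begin{proof}
The operator $T\partial_x$ has the real even symbol $-\xi\coth\xi$, so $\|u\|_{L^2}$ is conserved. Let
\[
\mathcal J=\int\tfrac18u_x^2+\tfrac38(Tu_x)^2+\tfrac34u^2Tu_x+\tfrac14u^4\,dx .
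\]
In $d\mathcal J/dt$, the terms of degree $2$, $4$ and $5$ vanish after integration by parts. The cubic terms reduce to $\frac34\int u_x(Tu_x)^2-\frac14\int u_x^3$. This is zero by Plancherel's theorem, because $\sum_{j<l}\coth\xi_j\coth\xi_l=-1$ when $\xi_1+\xi_2+\xi_3=0$. So $\mathcal J$ is conserved. Since $|\int u^2Tu_x|\lesssim\|u\|_{L^2}^{3/2}\|u\|_{H^1}^{3/2}$, the bound follows.
\end{proof}

\end{document}
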